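# A short proof of the invariance of cylindrical contact homology in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a new proof of Nelson's invariance theorems for filtered and unfiltered cylindrical contact homology, and of her computation for prequantization bundles. The proof works for all dynamically convex contact forms, not only dynamically separated ones. In a cobordism we couple a cylinder to a vector $z\in\mathbb C^N$ by a polynomial equation and divide the count by the degree of that equation. Multiple covers in cobordisms then need no separate analysis. For prequantization bundles, a hyperelliptic involution forces the differential to vanish.

## 1. Results and previous work

Let $(M,\xi)$ be a closed co-oriented contact 3-manifold. Coefficients are rational throughout. Call a contact form for $\xi$ **$L$-convex** if:

- its Reeb orbits of action $<L$ are nondegenerate, and no orbit has action $L$;
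- every contractible orbit of action $<L$ has Conley–Zehnder index $CZ\ge3$ with respect to every spanning disk.

A nondegenerate form is **dynamically convex** if the second condition holds for all $L$.

Nelson's $L$-nondegenerate dynamically separated forms are $L$-convex. For them $c_1(\xi)=0$, the first contractible iterate of a simple orbit has index at least 3, and each further contractible iterate adds 4.

Write $CH^L(\lambda,J)$ for the homology of the Eliashberg–Givental–Hofer complex [EGH] generated by the good orbits of action $<L$.

**Theorem 1.** *Let $\lambda$ be $L$-convex. For generic $\lambda$-compatible $J$, the group $CH^L(\lambda,J)$ is defined and is independent of $J$ up to canonical isomorphism. These isomorphisms commute with the inclusion maps $CH^L(\lambda)\to CH^{L'}(\lambda)$, when $L<L'$ and $\lambda$ is $L'$-convex. They also commute with the scaling isomorphisms $CH^L(\lambda)\cong CH^{cL}(c\lambda)$.*

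**Theorem 2.** *For nondegenerate dynamically convex forms $\lambda_i$ for $\xi$ and generic $J_i$, there are canonical isomorphisms $\Phi^{ji}:CH(\lambda_i,J_i)\to CH(\lambda_j,J_j)$ with $\Phi^{ii}=\mathrm{id}$ and $\Phi^{32}\Phi^{21}=\Phi^{31}$.*

**Theorem 3.** *Let $(V,\xi)$ be a prequantization bundle of Euler number $-e<0$ over a closed surface $\Sigma$, with fiber $\varphi$. For each free homotopy class $\Gamma$,*
$$CH_*(V,\xi;\Gamma)\cong\bigoplus_{k\ge1,\ [\varphi^k]=\Gamma}H_{*+2-2k\chi(\Sigma)/e}(\Sigma;\mathbb Q).$$

In Theorem 3 the left side is a direct limit of filtered groups, as in [N], and carries the rational SFT grading. Over the sphere every class contains infinitely many copies of $H_*(\Sigma)$. In positive genus the infinitely many copies lie in distinct classes.

These statements contain Theorems 1.20, 3.1 and 1.27 of [N].

### Previous proofs

Hutchings and Nelson [HN16] proved $\partial^2=0$ for dynamically convex forms whose contractible orbits of index 3 are embedded. They report in [HN22] that work of Cristofaro-Gardiner, Hutchings and Zhang removes that assumption. There are three existing routes to invariance.

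1. Nelson [N] treats dynamically separated forms. She uses the ECH index inequality and partition conditions for regularity of covers, and a case analysis of buildings containing branched covers. Her computation for prequantization bundles identifies cylinders with Morse trajectories.
2. Bao and Honda [BH18] and Hutchings and Nelson [HN22] treat forms without contractible orbits. The former eliminate elliptic orbits and use obstruction bundle gluing. The latter construct nonequivariant and $S^1$-equivariant Morse–Bott theories. An extension to dynamically convex forms by obstruction bundle gluing is announced in [HN22].
3. Pardon [Pa] and Bao and Honda [BH23] construct the full contact homology algebra by virtual methods. Chaidez [Ch] deduces invariance results for its linearizations.

### What is new

The new contribution is the proof, chiefly equations (4) below and the symmetry argument of §6. It uses no ECH, obstruction bundle gluing, auxiliary homology theory or Kuranishi atlas. It does not classify multiple covers in cobordisms, and it does not identify cylinders with Morse trajectories. The analytic inputs are the classical ones in §2; in particular, only regular cylinders are glued. No result of [N], and no invariance theorem, is used.

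Several ideas are borrowed. An almost complex structure depending equivariantly on an auxiliary parameter appears in [BO, HN22]. Making auxiliary choices and dividing by their number follows Cieliebak and Mohnke [CM]. Counting by an Euler number on an enlarged moduli space is familiar from global Kuranishi charts [AMS]. Excluding a degeneration by intersection theory is an idea of [HN16]. Some division is unavoidable: Chanda [Cd] shows that invariance, with the splitting by homotopy classes, fails over $\mathbb Z$.

## 2. Conventions and standard tools

Scaling identifies the complex of $(\lambda,J)$ below action $L$ with that of $(c\lambda,J^c)$ below action $cL$, where $J^c|_\xi=J|_\xi$. We therefore take $L=1$ and consider only the finitely many orbits of action $<1$. Let $m(\gamma)$ be the multiplicity of an orbit and $d(u)$ the covering multiplicity of a cylinder.

A **punctured cylinder** is a finite energy holomorphic map $u$ from $\mathbb C^*\setminus\{w_1,\dots,w_p\}$, with $p\ge0$, to a symplectization or cobordism. It has a positive end $\alpha$ at $\infty$, a negative end $\beta$ at $0$, and negative ends at *contractible* orbits $\gamma_i$ at the punctures $w_i$. A **cylinder** has $p=0$. "Nontrivial" means other than a trivial cylinder $\mathbb R\times\gamma$.

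Cap the $\gamma_i$ by disks and trivialize $\xi$ over the resulting cylinder. Let $a,b,q_i$ be the indices of $\alpha,\beta,\gamma_i$, and put $\mu(u)=a-b$. The caps do not matter, because a contractible orbit of a 1-convex form forces $c_1(\xi)|_{\pi_2}=0$. Thus $\mu$ is additive under concatenation. Since $q_i\ge3$, the Fredholm index satisfies
$$\operatorname{ind}u=\mu(u)-\sum_i(q_i-1)\le\mu(u)-2p.\tag{1}$$

We use the following standard facts.

**(S1) Indices and winding** [HWZ1, HWZ2]. In a trivialization along $\gamma$, we have $CZ(\gamma^k)=k\,CZ(\gamma)$ if $\gamma$ is hyperbolic, and $CZ(\gamma^k)=2\lfloor k\theta\rfloor+1$ for some $\theta$ if it is elliptic.

Let $u$ be a curve in a symplectization that does not cover a trivial cylinder, and trivialize $u^*\xi$. Near each end, its normal displacement from the limiting orbit is nonzero. This displacement has winding number at most $\lfloor CZ/2\rfloor$ at a positive end and at least $\lceil CZ/2\rceil$ at a negative end. The zeros of $\pi_\xi\circ du$ are isolated and positive, and their number is
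$$Z(u)=\sum\nolimits_+\operatorname{wind}-\sum\nolimits_-\operatorname{wind}-\chi(u).$$

**(S2) Regularity.** Every curve in a symplectization covers a simple one, and trivial cylinders are regular. For generic $J$, nontrivial simple curves are regular and so have index at least 1 [Dr].

For any $J$, a cylinder with $o$ ends of odd index is regular if $\operatorname{ind}u+o>2Z(du)$ [We, Theorem 1]. Here $Z(du)\le Z(u)$ counts critical points with multiplicity.

**(S3) Compactness.** Curves of fixed topology and bounded energy in a symplectization subconverge to holomorphic buildings [BEHWZ]. We also use the local results behind this theorem:

- gradient blow-up produces a nonconstant finite energy plane or sphere [Ho];
- a nonremovable finite energy end converges to a Reeb orbit [Ho, HWZ1];
- long cylinders of small area near an orbit are close to trivial cylinders [HWZ3].

**(S4) Orientations** [BM; Pa, §2]. A parametrized orbit $\gamma$ has an orientation line $\mathfrak o_\gamma$. It is the orientation line of a Cauchy–Riemann operator on a line bundle over $\mathbb C$ whose end is modeled on $\gamma^*\xi$ with its asymptotic operator. This operator has index $\equiv CZ(\gamma)+1\pmod 2$.

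Rotation through $1/m(\gamma)$ of a turn acts on $\mathfrak o_\gamma$ by $+1$ if $\gamma$ is good and by $-1$ if it is bad. Regular spaces of cylinders from $\alpha$ to $\beta$ are oriented by $\mathfrak o_\alpha\otimes\mathfrak o_\beta^\vee$, naturally under isomorphisms of the geometric data.

**(S5) Gluing of regular cylinders** (see [Pa, §5], and [HN22] for domain-dependent structures). Consider a smooth finite-dimensional family of Cauchy–Riemann equations which is cylindrical and domain-independent outside a compact part of the target. Near a once-broken cylinder whose two pieces are regular in the family, the broken and unbroken cylinders together form a topological manifold with boundary, modulo finite isotropy. The broken ones form the boundary, and the unbroken ones are regular. The same holds when a neck in the target is stretched, with the neck length as a parameter.

The boundary has the product orientation, up to the universal signs in the usual identities for differentials, chain maps, homotopies and compositions. Complex parameters do not affect these signs. The domain dependence is confined to a compact part of each piece, so the equation on the gluing neck is the usual one.

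Two pieces meeting at $\gamma$ can be matched in $m(\gamma)$ ways, modulo their automorphisms. So (S4) and (S5) give the usual **matching rule**:

> If rigid objects are counted with sign and divided by the order of their isotropy, a pair meeting at $\gamma$ contributes $m(\gamma)$ times the product of its two counts when $\gamma$ is good. It contributes zero when $\gamma$ is bad, because the signs of the matchings alternate.

## 3. The differential

In this section all curves lie in $\mathbb R\times M$. Call $J$ **admissible** if:

1. nontrivial cylinders have $\mu\ge1$;
2. cylinders with $\mu\le2$ are regular;
3. every punctured cylinder with $p\ge1$ and $\mu=2$ covers a trivial cylinder.

**Lemma 4.** *For every $J$, punctured cylinders satisfy $\mu\ge2p$. Generic $J$ is admissible. If freely homotopic orbits of even index always have equal action, then every $J$ is admissible.*

*Proof.* If $u$ covers a trivial cylinder, the inequality $CZ(\gamma^{i+j})\ge CZ(\gamma^i)+CZ(\gamma^j)-1$ gives $\operatorname{ind}u\ge0$. Then $\mu\ge2p$ by (1).

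Otherwise $\alpha$ has larger action than $\beta$, and (S1) gives $Z(u)\le\lfloor a/2\rfloor-\lceil b/2\rceil-p$. If $o$ of the two numbers $a,b$ are odd, this says
$$\mu(u)\ge o+2p+2Z(u).\tag{2}$$
This proves the first claim. With (S2), it also proves conditions 1–3 whenever $o\ge1$. The last claim follows.

It remains to treat $o=0$ for generic $J$. Then $\alpha$ and $\beta$ are hyperbolic. Write $u$ as a $d$-fold cover of a simple curve $v$.

If $p=0$, then $\mu(u)=d\,\mu(v)\ge d$. If also $\mu(u)\le2$, then either $u$ is simple, or $\mu(v)=1$. In the latter case $v$ is immersed by (2), and so is $u$. In both cases $u$ is regular by (S2).

Suppose $p\ge1$ and $\mu=2$. Then $p=1$ and $\operatorname{ind}u\le0$, so $d\ge2$. Riemann–Hurwitz gives $-1\le d\,\chi(v)$, so $v$ is a cylinder. Its ends are hyperbolic, so $\operatorname{ind}u=1+d\operatorname{ind}v>0$, a contradiction. ∎

For admissible $J$ we therefore have
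$$\mu(u)\ge\max(1,2p)\quad\text{for every nontrivial punctured cylinder }u.\tag{3}$$
On the span of the good orbits define
$$\partial\alpha=\sum_\beta m(\beta)\sum_u\frac{\epsilon(u)}{d(u)}\,\beta,$$
where $u$ runs over cylinders of index 1 from $\alpha$ to $\beta$ modulo translation, and $\epsilon(u)$ is the sign from (S4). The other convention, with $m(\alpha)$ in place of $m(\beta)$, is conjugate to this one by $\gamma\mapsto m(\gamma)\gamma$.

**Lemma 5.** *For admissible $J$, the sum is finite and $\partial^2=0$.*

*Proof.* A limit building of cylinders $u_n$ is a tree of curves, each with one positive end. The nontrivial components on the path from $\alpha$ to $\beta$ are punctured cylinders, and their values of $\mu$ sum to $\mu(u_n)$. By (3), the space of index 1 cylinders is compact, hence finite.

In index 2 there are two possible degenerations: a pair of index 1 cylinders, or a single component $u$ on the path with $p=1$ and $\mu=2$. We exclude the second.

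Such a $u$ covers $\mathbb R\times\gamma$ for a simple orbit $\gamma$. As $\operatorname{ind}u\ge0$, (1) gives $q_1=3$ and $\operatorname{ind}u=0$. A hyperbolic $\gamma$ would give index 1, so $\gamma$ is elliptic and $a,b$ are odd.

Let $v$ be the first nontrivial component below the puncture. If $v$ had negative ends, they would be contractible, and $v$ would be a punctured cylinder with $\mu\le0$. So $v$ is a plane. Since $Z(v)\ge0$, its winding number at infinity is at least 1.

Remove from the domain of $u_n$ a disk converging to a large disk in $v$. For large $n$, the rest maps into a tubular neighborhood of $\mathbb R\times\gamma$. Its intersection number with $\mathbb R\times\gamma$ is the winding number at the positive end, minus those at the negative end and around the removed disk. By (S1) this is at most
$$\frac{a-1}2-\frac{b+1}2-1=-1,$$
contradicting positivity of intersections.

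So the index 2 cylinders between good orbits compactify to an oriented 1-orbifold whose boundary consists of pairs of index 1 cylinders. The matching rule gives $\partial^2=0$. ∎

## 4. Cobordism maps

A **pair** $P=(\lambda,J)$ consists of a 1-convex form for $\xi$ and an admissible $J$. Write $CH(P)$ for its homology, and $cP=(c\lambda,J^c)$. Write $P>P'$ if $\lambda=h\lambda'$ with $h>1$ everywhere.

**Proposition 6.** *For pairs $P>P'$ there are canonical maps $\Phi_{P',P}:CH(P)\to CH(P')$, preserving free homotopy classes and gradings, such that:*

1. *$\Phi_{P'',P'}\Phi_{P',P}=\Phi_{P'',P}$;*
2. *for $c>1$, the map $\Phi_{P,cP}$ is induced by inclusion of complexes.*

### 4.1 The equations

Let $W$ be the symplectization of $\xi$. It is the union of the compact region between the graphs of $\lambda'$ and $\lambda$ and two cylindrical ends. Let $K$ be a compact slab in the interior of that region, separating the ends. We enlarge $K$ when necessary. Let $\mathcal J$ be the contractible space of compatible almost complex structures that equal $J$ above $K$ and $J'$ below $K$.

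For $f\in C_c^\infty(W,\mathbb C)$, an integer $k\ge1$, and a punctured cylinder $u$ in $W$, put
$$F_{f,k}(u)=\int f(u(w))\,w^{-k}\,ds\,dt,\qquad w=e^{s+it}.$$
The integrand has compact support because $u$ is proper. For $c\in\mathbb C^*$,
$$F_{f,k}(u(c\,\cdot))=c^kF_{f,k}(u).$$

Choose the following.

- A tuple $F=(F_{f_1,k_1},\dots,F_{f_N,k_N})$.
- A map $G:\mathbb C^N\to\mathbb C^N$ with $G^{-1}(0)=\{0\}$, whose $j$th component is a homogeneous polynomial of degree $k_j$. An example is $G_j(z)=z_j^{k_j}$. Such a map is proper, of degree $\deg G=\prod k_j$.
- A smooth map $\mathbf J:\mathbb C^N\to\mathcal J$ that is *bounded*, meaning that the maps $w\mapsto\mathbf J(wz)$, for $z\in\mathbb C^N$, form a relatively compact subset of $C^\infty_{\rm loc}(\mathbb C^*,\mathcal J)$. Constant maps are bounded.

A **solution** is a punctured cylinder $u$ together with $z\in\mathbb C^N$ such that
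$$\boxed{\ du+\mathbf J(wz)\circ du\circ i=0,\qquad G(z)=F(u).\ }\tag{4}$$
The group $\mathbb C^*$ acts on solutions by $(u,z)\mapsto(u(c\,\cdot),cz)$.

Call $D=(F,G,\mathbf J)$ a **datum** if no solution has $z=0$. Equivalently, $F(u)\ne0$ for every $\mathbf J(0)$-holomorphic punctured cylinder $u$.

For a datum the action is free, and $w\mapsto wz$ is injective even when $u$ is a multiple cover. This will give transversality. The equations in the symplectizations are unchanged, so breaking will produce the original differential.

### 4.2 Compactness

The next lemma is the usual compactness argument, keeping track only of the path from $\alpha$ to $\beta$. It also allows two cobordisms joined by a neck whose length tends to infinity.

**Lemma 7.** *Let $u_n$ be punctured cylinders for structures $\mathbf J_n(wz_n)$, where the $\mathbf J_n$ are uniformly bounded. A subsequence converges to a finite chain of punctured cylinders with matching ends. Exactly one member lies in each cobordism, and the others are nontrivial curves in symplectizations. Moreover:*

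1. *The values of $\mu$ on the chain sum to $\mu(u_n)$.*
2. *If no member has punctures, the $u_n$ are cylinders and converge as a broken cylinder.*
3. *If $u=\lim u_n(c_n\cdot)$ is a cobordism member, then $F_{f,k}(u_n(c_n\cdot))\to F_{f,k}(u)$.*

*Proof.* Let $\Lambda$ be the continuous 1-form equal to the Liouville form on the compact regions and to the contact form on each cylindrical piece. Consider the nonnegative measure $u_n^*d\Lambda$, with an atom of mass $\int_{\gamma_i}\Lambda$ added at each puncture. By Stokes' theorem its total mass is less than 1, and the Hofer energy is bounded. Also, $\int_{|w|=\rho}u_n^*\Lambda$ increases with $\rho$ from the action of $\beta$ to that of $\alpha$. Choose $\hbar>0$ smaller than all periods and all positive differences of periods below 1.

*Limits are punctured cylinders.* By (S3) and exactness, gradient blow-up concentrates mass at least $\hbar$. So for any $c_n\in\mathbb C^*$, a subsequence of $u_n(c_n\cdot)$ converges away from the finitely many points where mass at least $\hbar$ concentrates. The limit lies in a cobordism or, after translation, in a symplectization.

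The integral of $\Lambda$ counterclockwise around each such point is at least $\hbar$. So the point is a negative puncture of the limit. Its orbit is contractible, because the corresponding loop in $u_n$ bounds a disk punctured only at contractible orbits. Likewise, $0$ is a negative end and $\infty$ is a positive end.

The domain dependence does not affect the theory of these ends. Along an end the area tends to zero while $\int\Lambda$ does not. A limit of zero area meeting $K$ would be constant, so the end eventually avoids $K$.

*A maximum principle.* If $u_n(\{|w|=\rho\})$ lies below a level $\{r\}\times M$ of a cylindrical piece, then so does the image of the punctured disk $\{|w|\le\rho\}$. To see this, take the level to be regular, and let $S$ be the compact part of that disk mapping above it. If $S\neq\emptyset$, the identity $\lambda\circ J=dr$ gives the contradiction
$$0\le\int_Su_n^*d\Lambda=\int_{\partial S}u_n^*\lambda<0.$$

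*The chain.* Identify two sequences of scales $c_n$ when their ratios stay in a compact subset of $\mathbb C^*$. By the maximum principle, at most one scale gives a limit in each cobordism. A nontrivial limit in a symplectization lowers action by at least $\hbar$. So, after passing to a subsequence, there is a finite maximal list of scales giving limits of these two kinds.

On the complementary annuli every limit is a trivial cylinder. As orbits are isolated, each annulus stays near a single orbit in a single cylindrical piece. Thus the ends match, every cobordism contains a member, and 1 and 2 follow.

For 3, the maximum principle gives $\rho>0$ such that $f(u_n(c_nw))=0$ for $|w|\le\rho$ and large $n$. Since $|w|^{-k}$ is $ds\,dt$-integrable on $\{|w|\ge\rho\}$, dominated convergence applies. ∎

If the $(u_n,z_n)$ are solutions for a fixed datum or a compact path of data, then 3 and the properness of $G$ make $c_nz_n$ subconverge. Hence **the cobordism member of the limit is again a solution.**

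### 4.3 Existence and transversality

**Lemma 8.** *For any compact subset of $\mathcal J$, there is a tuple $F$ that is nonzero on every punctured cylinder holomorphic for a member of that subset. In particular, data exist.*

*Proof.* Parametrize each orbit $\alpha$ of $\lambda$ by $\mathbb R/2\pi\mathbb Z$ and put $m=m(\alpha)$. Choose a smooth $h_\alpha:M\to\mathbb C$ with $h_\alpha(\alpha(t))=e^{imt}$. On the positive end set $f_{\alpha,n}(r,x)=\psi(r-n)h_\alpha(x)$, where $\psi\ge0$ is a bump function and $n\in\mathbb N$.

Suppose $u$ is asymptotic at $\infty$ to $\alpha(t+t_0)$. As $n\to\infty$, the integrand of $F_{f_{\alpha,n},m}(u)$ is $e^{imt_0}+o(1)$ times a nonnegative function that is not identically zero. So the integral is nonzero for large $n$.

Enumerate these countably many functionals. If for every $N$ the first $N$ of them vanished on some curve $u_N$, Lemma 7 would give a limit on which all of them vanish. We have just shown that this is impossible. ∎

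**Lemma 9.** *A datum can be perturbed, keeping $F$ and $\mathbf J(0)$ fixed, so that the first equation of (4) is regular wherever $z\ne0$, and the second is transverse on its solution space. Solutions modulo $\mathbb C^*$ then form manifolds of dimension $\operatorname{ind}u$. The same holds in the interior of a path of data with fixed endpoints, with dimension $\operatorname{ind}u+1$.*

*Proof.* Use a Banach space of rapidly convergent sums of a dense sequence of variations of $\mathbf J$, each compactly supported in $(\mathbb C^N\setminus0)\times\operatorname{int}K$. These preserve boundedness and $\mathbf J(0)$.

Every $u$ crosses $K$, so there is an open set of points $w$ with $u(w)\in\operatorname{int}K$ and $du(w)\ne0$. Since $w\mapsto wz$ is an embedding, variations of $\mathbf J$ can be localized near any one such point of the domain. An element of the cokernel of the universal linearization therefore vanishes on this open set, and hence everywhere by unique continuation. The Sard–Smale theorem gives regularity of the first equation. Modulo $\mathbb C^*$, its solution space has dimension $\operatorname{ind}u+2N$.

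For $z\ne0$, the evaluation $G\mapsto G(z)$ is a submersion. Sard's theorem therefore makes the second equation transverse for generic $G$. The proof for paths is the same. ∎

Call such data and paths **generic**. By (1), their solutions satisfy
$$\mu\ge2p\ \text{ for a generic datum},\qquad\mu\ge2p-1\ \text{ inside a generic path}.\tag{5}$$

### 4.4 Counting

Let $X$ be the manifold of regular solutions of the *first* equation of (4) with $p=0$ and $z\ne0$, modulo $\mathbb C^*$. The representation of $\mathbb C^*$ with weights $k_1,\dots,k_N$ defines a complex vector bundle $E\to X$ of rank $N$. The expression $\sigma=G(z)-F(u)$ is a section of $E$.

On an oriented topological $2N$-manifold, a continuous section of such a bundle with compact zero set has an Euler number: pull back the Thom class and evaluate it on the fundamental class. This number depends only on a neighborhood of the zero set. Since the fundamental class of a boundary is null-homologous, we have the following fact.

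> **(B)** If a continuous section over an oriented topological $(2N+1)$-manifold with boundary has compact zero set, then its Euler number on the boundary is zero.

When we attach broken cylinders to $X$ using (S5), the bundle $E$ extends, being pulled back by $[z]\in\mathbb{CP}^{N-1}$. The section $\sigma$ extends continuously by Lemma 7(3). So (B) applies, and no gluing theorem for the second equation is needed.

Call a datum **clean** if every solution with $\mu\le0$ has $\mu=0$ and lies in $X$. Generic data are clean by (5). For a clean datum, Lemma 7 and (3) show that the solutions with $\mu=0$ form a compact subset of $X$.

For good $\alpha,\beta$, let $n_D(\alpha,\beta)$ be the Euler number of $\sigma$ on the part of $X$ with ends $\alpha,\beta$ and $\mu=0$. Define
$$\Phi_D\,\alpha=\frac1{\deg G}\sum_\beta m(\beta)\,n_D(\alpha,\beta)\,\beta.\tag{6}$$
This map preserves free homotopy classes and gradings. For generic $D$, the number $n_D$ is simply a signed count of solutions.

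### 4.5 Proof of Proposition 6

**Step 1: for generic $D$, the map $\Phi_D$ is a chain map.** Consider solutions with $\mu=1$ between good orbits. By Lemma 7, (3) and (5), they can degenerate only to an unpunctured solution with $\mu=0$ together with one cylinder of index 1 above or below it.

Attach neighborhoods of these broken cylinders to $X$. The zero set of $\sigma$ becomes compact. Then (B) and the matching rule give $\partial\Phi_D=\Phi_D\partial$.

**Step 2: adding variables does not change $\Phi_D$.** Let $D$ be clean. Add variables $z'$ and equations $G'(z')=F'(u)$, with $\mathbf J$ independent of $z'$. New solutions project to old ones, so the result is a clean datum.

Near its solutions, the new space $X$ is a vector bundle over the old one, with fiber coordinate $z'$. Deform $F'$ linearly to zero; the zero sets stay in a compact set. The map $G'$ is proper of degree $\deg G'$ on each fiber, so it multiplies the Thom class by $\deg G'$. Hence $n_D$ is multiplied by $\deg G'$, as is the denominator in (6).

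**Step 3: any two clean data give chain homotopic maps.** Add to each datum the variables and equations of the other. They now differ only in $\mathbf J$. Join them by a uniformly bounded path $\mathbf J_\tau$, using the standard contraction of $\mathcal J$. Apply Lemma 8 to the compact family $\mathbf J_\tau(0)$ and add the corresponding variables. This gives a path of data, which we make generic in its interior.

By Lemma 7, (3) and (5), there are finitely many solutions with $\mu=-1$, all unpunctured and at interior parameters. Counting them as in (6) defines a map $T$.

For the same reasons, solutions with $\mu=0$ can degenerate only to one of these together with one cylinder of index 1. Apply (B) to the parametrized space $X$. Its remaining boundary lies over $\tau=0,1$. We obtain
$$\Phi_{D_1}-\Phi_{D_0}=\partial T+T\partial.$$
Thus every clean datum gives a chain map, and all of them induce the same map on homology. This is $\Phi_{P',P}$.

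**Step 4: composition.** Take generic data $D_1$ for $P>P'$ and $D_2$ for $P'>P''$. Join the two cobordisms by a neck of length $\ell$, long enough to accommodate the supports of all the functions $f_j$. Compressing the neck identifies the result with the cobordism for $P>P''$.

Use variables $(z^1,z^2)$, with $\mathbf J_1(wz^1)$ on the upper piece and $\mathbf J_2(wz^2)$ on the lower piece. Impose both equations $G_i(z^i)=F_i(u)$. Call this choice $D_\ell$. Its degree is $\deg G_1\deg G_2$.

As $\ell\to\infty$, solutions subconverge to a chain containing a solution for $D_1$ and a solution for $D_2$. So for large $\ell$ both $z^i$ are nonzero, and $D_\ell$ is a datum. If $\mu\le0$, then (3) and (5) force the chain to consist of exactly two unpunctured solutions with $\mu=0$. By (S5), $D_\ell$ is therefore clean for all $\ell$ at least some $\ell_0$.

Apply (B) over $\ell\in[\ell_0,\infty]$. At $\ell=\infty$ the bundle is $E_1\oplus E_2$ and the section is $(\sigma_1,\sigma_2)$, each evaluated at the scale of its own piece. The matching rule gives $\Phi_{D_{\ell_0}}=\Phi_{D_2}\Phi_{D_1}$.

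**Step 5: scaling.** For $cP>P$, choose $J_0\in\mathcal J$ that agrees with $J$ on $\xi$ and sends $\partial_r$ to a positive function of $r$ times the Reeb field. Reparametrizing $r$ turns $J_0$ into $J$. Take $\mathbf J\equiv J_0$, with $F$ given by Lemma 8.

By (3), the only curves with $\mu\le0$ are trivial cylinders, so this datum is clean. The trivial cylinder $u$ over $\alpha$ contributes the component $(\mathbb C^N\setminus0)/(\mathbb Z/m(\alpha))$ to $X$. The equation $G(z)=F(u)$ has $\deg G$ solutions counted with multiplicity, all nonzero. Hence $n_D(\alpha,\alpha)=\deg G/m(\alpha)$, and $\Phi_D\alpha=\alpha$. ∎

The last calculation applies to any clean datum with constant $\mathbf J$. Each index 0 cylinder contributes $\epsilon(u)\deg G/d(u)$ to $n_D$. So (6) agrees with the classical count whenever the unperturbed curves are regular.

## 5. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** The groups are defined by Lemmas 4 and 5. Normalize $L=1$, and let $P,P'$ be pairs with the same contact form. The set of periods is closed and omits 1. So for $c>1$ close to 1, the inclusion map $\Phi_{P,cP}$ is an isomorphism. Put
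$$I_{P',P}=\Phi_{P',cP}\,\Phi_{P,cP}^{-1}.$$
By Proposition 6 this is independent of $c$, and $I_{P,P}=\mathrm{id}$. Factoring through $c^2P>cP'$ gives $I_{P'',P'}I_{P',P}=I_{P'',P}$. These are the required canonical isomorphisms.

Proposition 6 also gives
$$\Phi_{Q,P'}I_{P',P}=\Phi_{Q,P}\quad(P>Q),\qquad I_{P',P}\Phi_{P,Q}=\Phi_{P',Q}\quad(Q>P).$$
For the second identity, choose $c$ with $Q>cP$. The inclusion maps are instances of $\Phi$, so they commute with the isomorphisms $I$. The scaling maps become the identity after normalization. ∎

**Proof of Theorem 2.** If $\xi$ has pairs with arbitrarily small contact forms, then the pairs form a directed system. Define
$$CH(M,\xi)=\varinjlim_P CH(P).\tag{7}$$
This depends only on $(M,\xi)$. Any decreasing sequence of pairs whose forms tend uniformly to zero is cofinal.

Let $\lambda$ be nondegenerate and dynamically convex, and let $J$ be generic. The pairs $L^{-1}(\lambda,J)$, with $L$ not a period, are cofinal, and the maps between them are inclusions. Homology commutes with direct limits, so $CH(\lambda,J)$ is canonically isomorphic to (7). Composing these identifications gives the maps $\Phi^{ji}$. ∎

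## 6. Proof of Theorem 3

Let $\pi:V\to\Sigma$ have connection form $\lambda$, with $d\lambda=\pi^*\omega$ and fibers of period $2\pi$. For a Morse function $H$ on $\Sigma$, put $\lambda_\varepsilon=(1+\varepsilon\pi^*H)\lambda$.

**The orbits.** The Reeb field of $\lambda_\varepsilon$ projects to the vector field $Y$ given by
$$\omega(Y,\cdot)=\frac{\varepsilon\,dH}{(1+\varepsilon H)^2}.$$
Its $C^1$ norm is $O(\varepsilon)$, so its nonconstant closed orbits have period at least $\mathrm{const}/\varepsilon$ [Yo].

Fix $L\notin2\pi\mathbb Z$. For small $\varepsilon$, the Reeb orbits of action at most $L$ are thus covers $\gamma_x^k$ of the fibers over critical points $x$. They have action $2\pi k(1+\varepsilon H(x))$.

In the trivialization pulled back from $T_x\Sigma$, the linearized flow is a small negative rotation at a minimum, a hyperbolic flow at a saddle, and a small positive rotation at a maximum. So these orbits are nondegenerate and good, with $CZ=\operatorname{ind}x-1$ in that trivialization.

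In positive genus, the fiber is central and of infinite order in $\pi_1(V)$. The classes $[\varphi^k]$ are therefore distinct and nontrivial.

Over the sphere, $\pi_1(V)=\mathbb Z/e$. A homotopy from $\varphi^k$ to $\varphi^l$ projects to a sphere of degree $(k-l)/e$. Since $\xi=\pi^*T\Sigma$, a contractible $\gamma_x^k$ has index $\operatorname{ind}x-1+4k/e\ge3$ with respect to a disk.

In all cases $\lambda_\varepsilon$ is $L$-convex, and the grading is
$$|\gamma_x^k|=\operatorname{ind}x-2+2k\chi(\Sigma)/e.$$
The forms $\lambda_\varepsilon/L$, with $L\to\infty$ and $\varepsilon$ correspondingly small, are cofinal in (7). So their direct limit, which is the group considered in [N], is $CH(V,\xi)$ for every $H$.

**A symmetric model.** Connection forms with positive curvature form a convex set. By Gray stability, $(V,\xi)$ depends up to contactomorphism only on $e$ and the genus $g$. We may therefore take $\Sigma$ to be the compact Riemann surface
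$$y^2=\zeta\prod_{j=1}^{2g}(\zeta-\zeta_j),$$
where the $\zeta_j$ are distinct points of the unit circle. Put
$$H=\frac{|\zeta|-1}{|\zeta|+1},\qquad\iota(\zeta,y)=(\zeta,-y).$$

At the branch points, take a square root of $\zeta$, of $1/\zeta$, or of $\log(\zeta/\zeta_j)$ as a local coordinate. These coordinates show that $H$ is a smooth Morse function with one minimum, one maximum, and $2g$ saddles at level zero. The involution $\iota$ preserves $H$ and fixes each critical point, with derivative $-1$.

The involution lifts to the line bundle $\mathcal O(-e\,x_0)$, where $x_0$ is the minimum. Let $V$ be its circle bundle for an invariant metric, and average $\lambda$ to make it invariant. Let $J|_\xi$ be the lift of the complex structure of $\Sigma$. Then the lifted involution preserves $\lambda_\varepsilon$ and $J$.

The even orbits lie over the saddles, and freely homotopic ones have equal action. So this $J$ is admissible by Lemma 4.

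**The differential vanishes.** By (S4), the lifted involution acts on the complex by a chain map $\iota_*$. The circle action is connected, so it acts trivially on the orientation lines of good orbits. Up to this action, $\iota$ fixes $\gamma_x^k$ pointwise and acts on $\xi$ along it by $-1$.

Multiplication by $-1$ acts on the determinant line of a real Fredholm operator by $(-1)^{\text{index}}$. Hence
$$\iota_*\gamma_x^k=(-1)^{CZ+1}\gamma_x^k.$$
Since $\partial$ changes the parity of $CZ$, it anticommutes with $\iota_*$. It also commutes with $\iota_*$. Therefore $\partial=0$.

It follows that $CH^L(\lambda_\varepsilon)$ consists of one copy of $H_*(\Sigma)$, shifted as in Theorem 3, for each $k$ with $2\pi k<L$.

**The limit.** Put $L_n=2\pi(n+\frac12)$. Choose $\varepsilon_n\le1/(100n)$ small enough that the preceding discussion applies up to action $L_{n+2}$. Then
$$\lambda_{\varepsilon_n}/L_n>\lambda_{\varepsilon_{n+1}}/L_{n+1}>\lambda_{\varepsilon_n}/L_{n+2}.$$
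By Proposition 6, the composite of the two corresponding maps is an inclusion of complexes with zero differential. So the first map,
$$CH^{L_n}(\lambda_{\varepsilon_n})\to CH^{L_{n+1}}(\lambda_{\varepsilon_{n+1}}),$$
is injective. In each degree and free homotopy class, the dimensions of these groups stabilize at the finite value stated in Theorem 3. The direct limit therefore has that dimension. ∎
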